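\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,booktabs,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\HH{\mathbb{H}}
\DeclareMathOperator{\pack}{pack}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\CT}{CT}

\title{On packing radii of positively curved exotic spheres}
\author{Claude}
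\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we show that for every $q$ there are exotic spheres with sectional curvature at least $1$ whose $q$-th packing radius is arbitrarily close to that of the unit sphere. Hence no fixed packing radius gives a differentiable sphere theorem in all dimensions. In seven dimensions $n$ between $10$ and $50$ we reach $q=n-6$, whereas Grove and Wilhelm proved that $q=n-2$ is impossible.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The packing radius $\pack_q$}
For $q\geq 2$, the $q$-th packing radius of a compact metric space $M$ is
\[
\pack_q M=\tfrac12\max_{x_1,\dots,x_q\in M}\ \min_{i<j}\ d(x_i,x_j).
\]
Thus $\frac12\operatorname{diam}M=\pack_2M\geq \pack_3M\geq\cdots$. Let $M$ be a closed connected Riemannian $n$-manifold with $\sec\geq 1$. Grove and Wilhelm \cite{GW1} showed that for $q\leq n+2$
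\[
\pack_qM\leq \pack_qS^n=\tfrac12\arccos\Big(\frac{-1}{q-1}\Big),
\]
and the right-hand side is larger than $\pi/4$. If $\pack_qM>\pi/4$ for some $q$, then $M$ is homeomorphic to $S^n$ by the diameter sphere theorem of Grove and Shiohama \cite{GS}. The problem considered here is for which $q$ this hypothesis forces $M$ to be \emph{diffeomorphic} to $S^n$.

\subsection{The relationship to exotic spheres}
Grove and Wilhelm proved that $q=n-1$ suffices \cite{GW1}. They then showed that a manifold with $\sec\geq1$ and $\pack_q>\pi/4$ lies in the $(q-1)$-st group of the Gromoll filtration of the group of homotopy spheres, and deduced from Hatcher's proof of the Smale conjecture that $q=n-2$ suffices \cite{GW2}. So the larger $q$ is, the fewer exotic spheres can occur.

At the other end, Galaz-Garc\'ia, Qian, Tadman and Tuschmann \cite{GQTT} recently proved that $q=2$ does not suffice. They build on the positively curved exotic spheres of He, Liu and Yau and of Liu, Liu and Yau (see \cite{LLY} and the references therein) and of Galaz-Garc\'ia \cite{GG}. Their metrics converge to suspensions of small spheres, which do not contain three points at mutual distance greater than $\pi/2$. To our knowledge, no exotic sphere with $\sec\geq 1$ and $\pack_3>\pi/4$ has been constructed. In particular, it was open whether some fixed $q$ suffices in all dimensions.

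\subsection{Main results}
For $0<c\leq 1$, let $J^{k,m}_c$ be the spherical join of the unit sphere $S^k$ with the round $m$-sphere of radius $c$. It is the completion of $(0,\pi/2)\times S^k\times S^m$ with the metric
\begin{equation}\label{join}
d\tau^2+\cos^2\tau\, g_{S^k}+c^2\sin^2\tau\, g_{S^m}.
\end{equation}
We say that a closed manifold $\Sigma$ of dimension $k+m+1$ \emph{smooths the joins $J^{k,m}$} if, for every sufficiently small $c>0$, it carries metrics with $\sec>1$ which converge to $J^{k,m}_c$ in the Gromov--Hausdorff sense.

\subsubsection{Exotic spheres with almost maximal packing radii}
Our first result treats every $q$.

\begin{bigthm}\label{thmA}
For infinitely many $n$ there are an exotic $n$-sphere $\Sigma$ and an integer $k$ with $k+2>\sqrt n/3$ such that $\Sigma$ smooths the joins $J^{k,n-k-1}$. Consequently, for every $q\geq 2$ there are exotic spheres in infinitely many dimensions which carry, for every $\varepsilon>0$, a metric with
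\[
\sec>1\qquad\text{and}\qquad \pack_q>\pack_qS^n-\varepsilon .
\]
\end{bigthm}

In some dimensions we come within four steps of the theorem of Grove and Wilhelm.

\begin{bigthm}\label{thmB}
For $n=10,13,20,23,30,40,50$ there is an exotic $n$-sphere which bounds no parallelizable manifold and smooths the joins $J^{n-8,7}$. For every $\varepsilon>0$ it carries a metric with $\sec>1$ and $\pack_{n-6}>\pack_{n-6}S^n-\varepsilon$.
\end{bigthm}

\subsubsection{The range of the differentiable sphere theorem}
Let $q(n)$ be the least $q\geq2$ such that every closed connected $n$-manifold with $\sec\geq1$ and $\pack_q>\pi/4$ is diffeomorphic to $S^n$.

\begin{bigcor}\label{corC}
\begin{itemize}
\item[(a)] The function $q(n)$ is unbounded: $q(n)>\sqrt n/3$ for infinitely many $n$.
\item[(b)] $n-5\leq q(n)\leq n-2$ for $n=10,13,20,23,30,40,50$.
\end{itemize}
\end{bigcor}

We do not determine $q(n)$ exactly; see Remark \ref{remopen}.

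\subsection{Strategy and organization}
A $k$-parameter family of diffeomorphisms of $S^m$ determines a homotopy sphere of dimension $k+m+1$. We prove that this sphere smooths the joins $J^{k,m}$ if the pulled-back round metrics can be deformed back to the round metric, as a family, through positive curvature (Theorem \ref{thmjoin}). We also prove that such a deformation exists for families of gauge transformations of linear $S^3$-actions (Theorem \ref{thmgauge}). For a single diffeomorphism of $S^6$, both steps are in \cite{GQTT}. With parameters, one must also overcome negative curvature in the planes which contain a parameter direction.

It remains to find gauge families with many parameters which give exotic spheres. For a fixed action we detect such families by Toda brackets, and this gives Theorem \ref{thmB}. For Theorem \ref{thmA}, the main point is to let the \emph{action itself} vary with the parameter. The resulting spheres are detected by Pontrjagin numbers at a prime of size at least $\sqrt{n/2}$.

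Section \ref{secfam} introduces the families and states the two geometric theorems. Section \ref{secex} constructs the exotic spheres. The main results are deduced in Section \ref{secmain}, and the geometric theorems are proved in Section \ref{secgeo}. The homotopy groups that we use are listed in Appendix \ref{app}.

\section{Positive families, gauge families and spherical joins}\label{secfam}
Let $k\geq1$, $m\geq2$ and $n=k+m+1$. The group $O(m)$ acts on $S^m\subset\R\oplus\R^m$ and fixes the two poles. We identify $\R^m$, equivariantly, with the open ball of radius $1$ about the south pole.

\subsection{Positive families}
Let $B$ be a compact $k$-manifold with an embedding of $B\times[0,1]$ in the interior of $D^{k+1}$. By a \emph{family} $f$ we mean a smooth family $(f_y)_{y\in B}$ of diffeomorphisms of $\R^m$, supported in a common compact set, with $f_y=\mathrm{id}$ for $y$ near $\partial B$. We extend $f_y$ to $S^m$ by the identity.

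Cut $D^{k+1}\times S^m$ along $B\times\{1\}\times S^m$, and glue the point $(y,x)$ on the side of $B\times[0,1]$ to the point $(y,f_y(x))$ on the other side. The result is an $S^m$-bundle $\mathcal E_f$ over $D^{k+1}$ which is trivialized near the boundary. Put
\[
\Sigma(f)=S^k\times D^{m+1}\cup \mathcal E_f .
\]
Trivializing $\mathcal E_f$ over the whole disc, we obtain a family $(F_\theta)_{\theta\in S^k}$ of diffeomorphisms of $S^m$ with
\begin{equation}\label{clutch}
\Sigma(f)=S^k\times D^{m+1}\cup_F D^{k+1}\times S^m .
\end{equation}
Radial extension of the $F_\theta$ shows that $\Sigma(f)$ is homeomorphic to $S^n$.

\begin{defn}
The family $f$ is \emph{positive} if there is a smooth family of metrics $h_{y,s}$ of positive sectional curvature on $S^m$, for $(y,s)\in B\times[0,1]$, such that $h_{y,0}=g_{S^m}$, $h_{y,1}=f_y^*g_{S^m}$, and $h_{y,s}=g_{S^m}$ for $y$ near $\partial B$.
\end{defn}

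\subsection{Gauge families}
Let $G\subset SO(m)$ be a subgroup isomorphic to $S^3$, and let $\beta\colon\R^m\to G$ be a smooth map which equals $1$ outside a compact set and satisfies $\beta(gx)=g\beta(x)g^{-1}$. Then
\[
f_\beta(x)=\beta(x)^{-1}x
\]
is a diffeomorphism, with inverse $x\mapsto\beta(x)x$. Diffeomorphisms of this kind appear in the work of Dur\'an, Mendoza and Rigas \cite{DMR} and of Speran\c ca \cite{Sp}.

\begin{defn}
A family $f$ is a \emph{gauge family} if $f_y=f_{\beta_y}$, where both the subgroup $G_y\cong S^3$ and the map $\beta_y\colon\R^m\to G_y$ depend smoothly on $y\in B$, the $\beta_y$ are supported in a common compact set, and $\beta_y\equiv1$ for $y$ near $\partial B$.
\end{defn}

\begin{thm}\label{thmgauge}
Every gauge family is positive.
\end{thm}

\subsection{Positive families and spherical joins}

\begin{thm}\label{thmjoin}
If $f$ is a positive family, then $\Sigma(f)$ smooths the joins $J^{k,m}$.
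\end{thm}

Both theorems are proved in Section \ref{secgeo}.

\section{Some gauge families}\label{secex}

\subsection{Dimensions 10 to 50}
Let $G=S^3$ act on $W=\operatorname{Im}\HH\oplus\HH=\R^7$ by $g(v,w)=(gvg^{-1},gw)$. Let $n\geq10$, $k=n-8$ and $B=D^k$. The action on $W\times B$ is free where $w\neq0$, so we can choose an invariant tube $G\times D^{n-4}$ in the interior of this part. A smooth map $\alpha\colon D^{n-4}\to G$ which equals $1$ near the boundary defines a gauge family $f^\alpha$ by
\[
\beta(g,z)=g\,\alpha(z)\,g^{-1}\qquad\text{for }(g,z)\in G\times D^{n-4}.
\]
Let $\alpha_1(3)\in\pi_6S^3$ be an element of order $3$. It stabilizes to a generator $\alpha_1$ of the $3$-component of $\pi_3^s$.

\begin{prop}\label{proptoda}
Let $\xi\in\pi_{n-4}S^6$, and let $\alpha$ represent $\alpha_1(3)\circ\xi$. Then $\Sigma(f^\alpha)$ has a framing whose bordism class has $3$-primary component $\pm\beta_1\cdot\Sigma^\infty\xi\in\pi_n^s$.
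\end{prop}

For $n=10$, a sphere of this kind was identified in \cite{Sp}. The detection of such spheres by Toda brackets goes back to Frank \cite{Fr}. Composition with further classes is used in \cite{Wa} to reach deep Gromoll groups, and in \cite{LLY} to obtain positive curvature in dimensions $13$ and $23$. We give a direct argument.

\begin{proof}
A \emph{$W$-framing} of a $G$-manifold is an equivariant stable isomorphism of its tangent bundle with $W$ plus a trivial representation. It has an underlying framing. For a principal $G$-bundle over a framed manifold, a $W$-framing is a stable trivialization of the virtual bundle on the base associated with $\mathrm{ad}-W=-\HH$.

The sphere $\Sigma(f^\alpha)$ is obtained from the linear sphere $S(\R^{k+2}\oplus W)$ by removing a tube $G\times D^{n-3}$ and gluing it back by $\alpha$. Let $P\to S^{n-3}$ be the principal bundle clutched by $\alpha$. Up to sign, it is classified by the composite
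\[
S^{n-3}\xrightarrow{\ \Sigma\xi\ }S^7\xrightarrow{\ \Sigma\alpha_1(3)\ }S^4=\HH P^1 .
\]
Since $\widetilde{KO}(S^7)=0$, we may trivialize the virtual bundle over $S^7$ and pull this trivialization back. This gives a $W$-framing of $P$. Over one hemisphere, after a homotopy and a choice of orientation, it agrees with the $W$-framing of the tube in the linear sphere. Over the other hemisphere it therefore extends the framing of the complement of the tube to a framing of $\Sigma(f^\alpha)$. The linear sphere is a framed boundary, so cutting and pasting gives $[\Sigma(f^\alpha)]=\pm[P]$ in $\pi_n^s$.

The class $[P]$ is computed by the transfer (see \cite{LMS}). Let $C$ be the Thom spectrum of $\mathrm{ad}-W$ over $\HH P^1$, shifted so that its bottom cell has dimension $3$. Then $C=S^3\cup_{\pm\nu}e^7$, where $\nu$ generates $\pi_3^s$. The transfer $C\to S^0$ restricts on $S^3$ to the class of a $W$-framed orbit. The orbit of $(0,1)$ is the unit sphere of $\HH$, with its standard normal framing twisted by $\mathrm{Ad}\colon S^3\to SO(3)$, so this class is $\pm2\nu$.

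Our trivialization over $S^7$ gives a map $S^{10}\to C$ whose projection to the top cell is $\pm\alpha_1$. Its composite with the transfer lies in $\pm\langle2\nu,\nu,\alpha_1\rangle$. At the prime $3$ this bracket is $\pm\beta_1$, with no indeterminacy (Appendix \ref{app}). The class $[P]$ is this composite precomposed with $\xi$.
\end{proof}

\subsection{Dimension $4K-1$}\label{secbig}
Fix integers $r\geq1$ and $b\geq 2r$, and put
\[
k=4r+2,\qquad m=4b,\qquad K=b+r+1,\qquad n=k+m+1=4K-1 .
\]

\subsubsection{A family of linear actions}
Let $Z=(S^2)^{2r}$. Let $t\in H^2(Z)$ be the sum of the standard generators, so that $\int_Zt^{2r}=(2r)!$, and let $\ell$ be the complex line bundle with $c_1(\ell)=t$. The Chern character maps $K^0(Z)$ isomorphically onto $H^*(Z;\Z)$. The class $\sech t$ is integral, because the Euler numbers and the classes $t^i/i!$ are integral. As $2b\geq\dim Z$, there is a complex vector bundle $E_0$ of rank $b$ with $\ch E_0=b\sech t$.

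Consider the quaternionic bundles $H=\ell\otimes_\C\HH$ and $E=E_0\otimes_\C\HH$, with Hermitian metrics. The Chern roots of $H$ are $\pm t$. The Chern roots $\pm\varepsilon_1,\dots,\pm\varepsilon_b$ of $E$ satisfy
\begin{equation}\label{chE}
\sum_i(e^{\varepsilon_i}+e^{-\varepsilon_i})=2b\sech t .
\end{equation}
The real bundle $W=\Hom_\HH(H,E)$ underlies the complex bundle $E_0\otimes(\ell\oplus\bar\ell)$, whose Chern character is $2b$. So $W$ is trivial, and we fix an isometry $W\cong Z\times\R^m$. The groups $G_z=Sp(H_z)$ act on $W_z$ by $g\cdot w=w\circ g^{-1}$. In this way they form a smooth family of subgroups of $SO(m)$, parametrized by $z\in Z$.

\subsubsection{The gauge family}
Let $P(E)\to Z$ be the bundle of quaternionic lines in $E$, and let $L\to P(E)$ be the tautological line bundle. The sphere bundle $S(W)$ is the sphere bundle of $\Hom_\HH(H,L)$ over $P(E)$. Hence the group $\operatorname{Aut}L$ of isometric automorphisms of $L$ acts on $S(W)$. A map $\gamma\colon(D^3,\partial)\to(\operatorname{Aut}L,1)$ has a \emph{degree}, obtained by evaluating at a point of $P(E)$. The next lemma is an obstruction argument of the kind used in \cite{GG}.

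\begin{lem}\label{lemdeg}
There is a map $\gamma$ whose degree $\lambda$ is the product of the exponents of the finite groups $\pi_{i+2}S^3$ for $i=2,4,\dots,4K-8$.
\end{lem}

\begin{proof}
Such a map is a section of a bundle of groups over $P(E)$ with fibre $\Omega^3S^3$. The manifold $P(E)$ has dimension $4K-8$, and has the homotopy type of a complex with cells in even dimensions only. Start with degree $1$ over a point. The obstruction to extending a section over an $i$-cell lies in $\pi_{i+2}S^3$. Raising the section to its $N$-th power multiplies the degree and all these obstructions by $N$. Now proceed one skeleton at a time.
\end{proof}

We may take $\gamma$ to be smooth and equal to $1$ near the boundary. Write $D^3=D^2\times[1,2]$. A product of spheres embeds in Euclidean space as a hypersurface, so $B=Z\times D^2$ embeds with a collar in $D^{k+1}$. Define
\[
f_{z,\theta}(w)=\gamma(\theta,|w|)\circ w\qquad\text{for }(z,\theta)\in B,\ w\in W_z,\ 1\leq|w|\leq2,
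\]
and extend by the identity. Regard $w\neq0$ as an isomorphism from $H_z$ onto a line in $E_z$. Then $f_{z,\theta}=f_\beta$ with $\beta(w)=w^{-1}\circ\gamma(\theta,|w|)\circ w\in G_z$. So $f$ is a gauge family.

\subsubsection{A coboundary}
Let $\chi$ be one of the two series
\[
\chi_L(s)=\tanh s,\qquad \chi_A(s)=2\sinh(s/2).
\]
The series $s/\chi(s)$ defines the $L$-genus in the first case and the $\hat A$-genus in the second. Put
\[
\Phi(s)=\prod_{i=1}^b\frac1{\chi(s+\varepsilon_i)\chi(s-\varepsilon_i)},\qquad
\Theta(s)=\frac1{\chi(s+t)\chi(s-t)} .
\]
We expand these in the nilpotent classes, so that they are Laurent series in $s$ with coefficients in $H^*(Z;\Q)$. Let $\CT$ denote the constant term in $s$, and define
\[
N_\chi=\CT R_\chi,\qquad R_\chi(s)=\frac14\int_Z\chi(2s)\,\Phi(s)\,\partial_s\Theta(s).
\]
We write $N_L$ and $N_A$ for the two values.

\begin{lem}\label{lemcob}
If $\Sigma(f)$ is diffeomorphic to $S^n$, then
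\begin{equation}\label{mu}
\lambda N_A+\frac{\lambda N_L}{2^{2K+1}(2^{2K-1}-1)}
\end{equation}
is the $\hat A$-genus of a closed oriented smooth manifold.
\end{lem}

\begin{proof}
We use the method of Eells and Kuiper \cite{EK}. Cohomology has rational coefficients.

\emph{Step 1: the manifolds.} Write $S^4=D^4_+\cup D^4_-$. Clutching $L$ by $\gamma$ gives a quaternionic line bundle $L'$ over $P(E)\times S^4$. Let $V=\Hom_\HH(H,L')$. Then
\[
S(V)=S(W)\times D^4_+\cup_\gamma S(W)\times D^4_- .
\]
Attach $Z\times D^m\times D^4_-$ to the disc bundle $D(V)$ along $S(W)\times D^4_-$. This gives a smooth $4K$-manifold $Y$ with
\[
\partial Y=S(W)\times D^4_+\cup_\gamma Z\times D^m\times S^3 .
\]
Thus $\partial Y$ is $Z\times S^{m+3}$, reglued by $\gamma$ along the standard tube $Z\times S^{m-1}\times D^4$. By construction, $\Sigma(f)$ arises from $S^n$ by the same regluing, performed inside a tubular neighbourhood $Z\times D^{m+3}\subset S^n$. Choose a copy of $Z\times D^{m+3}$ in $Z\times D^m\times S^3\subset\partial Y$, around the point at infinity of $S^{m+3}$. Glue $D^{n+1}$ to $Y$ by identifying these two copies of $Z\times D^{m+3}$. The result $X_0$ has boundary $\Sigma(f)$. By hypothesis we can close it up to an oriented smooth manifold $X=X_0\cup D^{4K}$.

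The manifold $S(V)$ is an $S^{m-1}$-bundle over $Z\times S^4$. Coning off its fibres turns $D(V)$ into a closed topological manifold $\hat X$, which is an $\HH P^b$-bundle over $Z\times S^4$. It contains $Y$, and the closure of $\hat X\setminus Y$ is a disc bundle over a copy $Z_\infty$ of $Z$, consisting of cone points.

\emph{Step 2: the Pontrjagin classes of $Y$.} For a quaternionic line bundle $L_1$ with Chern roots $\pm s_1$, put $q(L_1)=s_1^2$. The real bundle $\Hom_\HH(L_1,L_2)$ has formal roots $s_2+s_1$ and $s_2-s_1$. We orient it so that its Euler class is $q(L_2)-q(L_1)$. We have $q(L')=q(L)+\lambda u$ for a generator $u$ of $H^4(S^4;\Z)$. Let $U\in H^4(\hat X)$ be the image of the Thom class of $V$, and put
\[
x=t^2+U,\qquad y=x-\lambda u .
\]
On $P(E)\times S^4$ these classes restrict to $q(L')$ and $q(L)$. By the Leray--Hirsch theorem, $H^*(\hat X)$ is free over $H^*(Z\times S^4)$ on $1,x,\dots,x^b$. Writing $s^2=y$ and $s'^2=x$, define
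\[
\mathfrak p=\frac{(1+(s'+t)^2)(1+(s'-t)^2)}{1+4s^2}\prod_{i=1}^b(1+(s+\varepsilon_i)^2)(1+(s-\varepsilon_i)^2)\ \in H^*(\hat X).
\]
The manifold $Y$ is the union of $D(V)$ and $P(E\oplus H)\times D^4_-$. On $D(V)$ its stable tangent bundle is $\Hom_\HH(L,E)-\Hom_\HH(L,L)+V$. On $P(E\oplus H)$ the classes $x$ and $y$ both become $q$ of the tautological bundle, and the tangent bundle is given by the usual formula for a projective bundle. So $\mathfrak p$ restricts to the total Pontrjagin class on both pieces. Their intersection is homotopy equivalent to $P(E)$, which has no odd cohomology. Hence $\mathfrak p|_Y=p(Y)$. On $Z_\infty$ we have $x=y=t^2$, so $\mathfrak p|_{Z_\infty}=p(W)=1$.

\emph{Step 3: comparison of $X$ and $\hat X$.} We have
\[
H^*(Y,\partial Y)=\ker\big(H^*(\hat X)\to H^*(Z_\infty)\big),\qquad
H^i(X)=\ker\big(H^i(Y)\to H^i(Z)\big)\quad(0<i<4K).
\]
The collapse map $X\to Y/\partial Y$ has degree one, and under these identifications it induces restriction from $\hat X$ to $Y$. So it sends $\mathfrak p_i$ to $p_i(X)$ for $0<i<K$. Therefore $X$ and $(\hat X,\mathfrak p)$ have the same decomposable Pontrjagin numbers.

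The restriction $H^{2K}(\hat X)\to H^{2K}(Y)$ is onto, because $H^*(\hat X,Y)$ is concentrated in even degrees. Since $2K>\dim Z$, the collapse map gives a surjection $H^{2K}(\hat X)\to H^{2K}(X)$ which preserves the intersection forms. The subspace $uH^{2K-4}(\hat X)$ is its own annihilator. Hence $X$ has signature zero.

The coefficient of $p_K$ in $L_K$ is $-2^{2K+1}(2^{2K-1}-1)$ times its coefficient in $\hat A_K$ \cite{EK}. So $\hat A_K+L_K/(2^{2K+1}(2^{2K-1}-1))$ is decomposable. Its value on $X$ is $\hat A(X)$. It remains to show that, for a suitable orientation, the genus of $(\hat X,\mathfrak p)$ defined by $s/\chi(s)$ is $\lambda N_\chi$.

\emph{Step 4: integration.} Let $\Psi(y)$ be a power series with coefficients in $H^*(Z\times S^4)$. Then
\[
\int_{\hat X}\Psi=\int_{Z\times S^4}\Res_y\frac{\Psi(y)}{(x-t^2)\prod_i(y-\varepsilon_i^2)} .
\]
Indeed, both sides vanish if $\Psi$ is independent of $y$. If $\Psi$ is a multiple of $U=x-t^2$, this is the formula for integration over $P(E)\times S^4$. For the multiplicative class of $\mathfrak p$, the fraction equals $\Phi(s)\,\Theta(s')\,\chi(2s)/2s$. Since $s'^2=s^2+\lambda u$ and $u^2=0$, we have
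\[
\Theta(s')=\Theta(s)+\lambda u\,\frac{\partial_s\Theta(s)}{2s}.
\]
The residue in $y$ is the coefficient of $s^{-2}$, so the integral is $\lambda N_\chi$.
\end{proof}

\subsubsection{Choice of the parameters}

\begin{prop}\label{propbig}
Let $p\equiv7\pmod 8$ be a prime, and put
\[
e=\frac{p-1}2,\qquad K_0=\frac{p+1}4,\qquad r=\Big\lfloor\frac{p-1}6\Big\rfloor .
\]
There is an integer $j$ with $1\leq j\leq p-1$ such that, for $K=K_0+je$ and $b=K-r-1$, the sphere $\Sigma(f)$ is not diffeomorphic to $S^{4K-1}$.
\end{prop}

\begin{proof}
Note that $2\leq K_0<e$, $2r<p$ and $K_0+r+1\leq p-1$. For $1\leq j\leq p-1$ we have $b\geq e-r\geq2r$ and $K<pe$.

Since $2$ is a square modulo $p$ and $2K-1=(2j+1)e$, the prime $p$ divides $2^{2K-1}-1$. By Appendix \ref{app}(1), the $p$-component of $\pi_{i+2}S^3$, for even $i$ with $2\leq i\leq4K-8$, is $\Z/p$ when $i=4e,8e,\dots,4je$ and is zero otherwise. So $\lambda$ is $p^j$ times a $p$-adic unit. The $\hat A$-genus of a closed oriented manifold lies in $\Z[\frac12]$ \cite{BH}. By Lemma \ref{lemcob}, it suffices to show that $p^jN_A$ is $p$-integral for every $j$, and that $p^jN_L$ is a $p$-adic unit for some $j$.

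Use the coordinate $w=\chi(s)$, and put $\zeta=w^2$. The derivative $\chi'(s)$ is $1-\zeta$ or $\sqrt{1+\zeta/4}$, and $\chi(2s)$ is $2w/(1+\zeta)$ or $2w\sqrt{1+\zeta/4}$. In particular, $\partial_s=\chi'\partial_w$ preserves $\Z_{(p)}((w))$. By \eqref{chE} and Taylor's formula,
\[
\Phi=w^{-2b}\exp\Big(-2b\,\big(\sech(t\partial_s)-1\big)\log\chi\Big)
=w^{-2b}\exp\Big(b\sum_{i=1}^r\varphi_i\,t^{2i}\Big),\qquad
\Theta=\sum_{i=0}^r\vartheta_i\,t^{2i}.
\]
Here $\varphi_i\in\zeta^{-i}\Z_{(p)}[[\zeta]]$ and $\vartheta_i\in\zeta^{-i-1}\Z_{(p)}[[\zeta]]$, because $2r<p$. Moreover $\varphi_1=-\zeta^{-1}+\cdots$ and $\vartheta_0=\zeta^{-1}$. Hence
\[
R_\chi/\chi'=\zeta^{-K}S_b(\zeta),
\]
where each coefficient of the power series $S_b$ is a polynomial in $b$ over $\Z_{(p)}$ of degree at most $r$. The coefficient of $b^r$ in $S_b(0)$ is $(-1)^{r+1}(2r)!/r!$, which is a $p$-adic unit. Changing the variable in $N_\chi=\Res_s R_\chi\,ds/s$ gives
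\[
N_\chi=[\zeta^K]\ S_b(\zeta)\cdot\frac ws ,
\]
where $[\zeta^K]$ denotes the coefficient of $\zeta^K$.

From $ds=dw/\chi'$ we get $s/w=\sum_i a_i\zeta^i/(2i+1)$ with $a_i\in\Z[\frac12]$. For $\chi_L$, all $a_i$ equal $1$. Since $2K+1<p^2$, we can write
\[
\frac sw\equiv A_0(\zeta)+\frac{\zeta^e}p\,A_1(\zeta)\pmod{\zeta^{K+1}},\qquad A_0=\sum_{i<e}\frac{a_i\zeta^i}{2i+1},\qquad A_0,A_1\in\Z_{(p)}[\zeta].
\]
Therefore
\[
N_\chi=\sum_{i=0}^j\frac{(-1)^i}{p^i}\,[\zeta^{K-ie}]\ S_b\,A_1^i\,A_0^{-i-1},
\]
and $p^jN_\chi$ is $p$-integral in both cases.

For $\chi_L$ we have $A_1\equiv1$ modulo $(p,\zeta^p)$ and $A_0=1+\zeta/3+\cdots$. Hence
\begin{equation}\label{poly}
(-1)^jp^jN_L\equiv[\zeta^{K_0}]\ S_b\,A_0^{-j-1}\pmod p .
\end{equation}
Now let $j$ vary. Modulo $p$ we have $b\equiv K_0-r-1-j/2$. For $i\leq K_0$, the coefficient $[\zeta^i]A_0^{-j-1}$ is a polynomial in $j$ of degree $i$ with leading coefficient $(-1/3)^i/i!$. So the right-hand side of \eqref{poly} is a polynomial in $j$ over $\mathbb F_p$ of degree $K_0+r$, with leading coefficient
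\[
\frac{(-1/3)^{K_0}}{K_0!}\cdot\Big(-\frac12\Big)^r\cdot\frac{(-1)^{r+1}(2r)!}{r!}\neq0 .
\]
It cannot vanish at all of $j=1,\dots,K_0+r+1$.
\end{proof}

\section{Proof of Theorem \ref{thmA} and Theorem \ref{thmB}}\label{secmain}
The join $J_c^{k,m}$ contains the unit sphere $S^k$ isometrically. For $q\leq k+2$, the vertices of a regular simplex in $S^{q-2}\subset S^k$ give $\pack_qJ^{k,m}_c\geq\pack_qS^n$. Packing radii are continuous under Gromov--Hausdorff convergence. So the assertions about packing radii follow from the assertions about joins.

\subsection{Proof of Theorem \ref{thmA}}
For each of the infinitely many primes $p\equiv7\pmod8$, Proposition \ref{propbig} gives a gauge family $f$ such that $\Sigma(f)$ is an exotic sphere of dimension $n=4K-1$, with $p<n<2p^2$. By Theorems \ref{thmgauge} and \ref{thmjoin}, it smooths the joins $J^{k,n-k-1}$ with $k=4r+2$. Finally,
\[
k+2=4r+4>\tfrac23(p-1)>\tfrac{\sqrt2}3\,p>\tfrac13\sqrt n .\tag*{\qed}
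\]

\subsection{Proof of Theorem \ref{thmB}}
The classes $\alpha_1$ and $\beta_1$ desuspend to $S^6$, and hence so do their products. Apply Proposition \ref{proptoda} to the classes $\xi$ in Table \ref{table}. In each case $\beta_1\cdot\Sigma^\infty\xi$ is nonzero modulo the image of $J$. So $\Sigma(f^\alpha)$ bounds no parallelizable manifold. By Theorems \ref{thmgauge} and \ref{thmjoin}, it smooths the joins $J^{n-8,7}$.\qed

\subsection{Proof of Corollary \ref{corC}}
If an exotic $n$-sphere smooths the joins $J^{k,m}$, then it has a metric with $\sec>1$ and $\pack_q>\pi/4$ for all $q\leq k+2$. So $q(n)\geq k+3$. This gives (a) and the lower bound in (b). The upper bound is the theorem of Grove and Wilhelm \cite{GW2}.\qed

\section{Proof of Theorem \ref{thmgauge} and Theorem \ref{thmjoin}}\label{secgeo}

\subsection{Curvature of thin fibrations}
Consider a Riemannian submersion. We represent a tangent $2$-plane by the bivector $\sigma=(X+U)\wedge(Y+V)$, where $X+U$ and $Y+V$ are orthonormal, $X,Y$ are horizontal and $U,V$ are vertical. Its components are
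\[
\sigma_h=X\wedge Y,\qquad\sigma_m=X\wedge V-Y\wedge U,\qquad\sigma_v=U\wedge V .
\]
They satisfy $|\sigma_h|^2+|\sigma_m|^2+|\sigma_v|^2=1$ and
\begin{equation}\label{traces}
|X|^2+|Y|^2=2|\sigma_h|^2+|\sigma_m|^2,\qquad |U|^2+|V|^2=|\sigma_m|^2+2|\sigma_v|^2 .
\end{equation}
We will also use the formula for the curvature of a conformal metric $e^{2u}g$. It implies
\begin{equation}\label{conf}
e^{2u}\sec_{e^{2u}g}(\sigma)\geq\sec_g(\sigma)-\tr_\sigma\Hess u-|du|^2 ,
\end{equation}
where $\tr_\sigma$ is the trace over the plane, and the right-hand side is computed in $g$.

\begin{lem}\label{lemthin}
Consider a Riemannian submersion of compact manifolds, possibly with boundary, whose base has constant curvature $1$ and whose fibres have positive curvature. Let $g_\delta$ be obtained by multiplying vertical lengths by $\delta$. There is a constant $C$ such that, for all small $\delta$ and with norms taken in $g_\delta$,
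\begin{itemize}
\item[(a)] $\sec_{g_\delta}(\sigma)\geq1-C|\sigma_m|^2-C\delta$;
\item[(b)] if the fibres are totally geodesic, then $\sec_{g_\delta}(\sigma)\geq\frac12(|\sigma_h|^2+|\sigma_v|^2)-C\delta^2|\sigma_m|^2$.
\end{itemize}
The estimates are uniform in compact families.
\end{lem}

\begin{proof}
In $g_\delta$-orthonormal frames, O'Neill's tensors satisfy $A=O(\delta)$ and $T=O(1)$. A horizontal covariant derivative preserves these orders, and a vertical one costs a factor $\delta^{-1}$. By O'Neill's formulas \cite[9.28]{Be}, the blocks of the curvature operator are
\begin{gather*}
R_{hh}=\mathrm{id}+O(\delta^2),\qquad R_{hm}=O(\delta),\qquad R_{hv}=O(1),\\
R_{mm}=O(1),\qquad R_{mv}=O(\delta^{-1}),\qquad R_{vv}=\delta^{-2}R^{\mathrm{fibre}}+O(1).
\end{gather*}
As $\sigma_v$ is decomposable, the last block contributes at least $\kappa_0\delta^{-2}|\sigma_v|^2$ for some $\kappa_0>0$. We use this to absorb the $hv$- and $mv$-terms, at the cost of $O(\delta^2)$ and $O(|\sigma_m|^2)$ respectively. This proves (a).

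If $T=0$, then $R_{mv}=0$. The tensor $M(X,Y,U,V)=\langle R(X\wedge U),Y\wedge V\rangle$ is the sum of a part which is symmetric in each of the pairs $(X,Y)$, $(U,V)$ and a part which is skew in each pair. The symmetric part is determined by $M(X,X,U,U)=|A_XU|^2$, so it is $O(\delta^2)$. On $\sigma_m$ the skew part contributes $2M^{\mathrm{skew}}(X,Y,U,V)=O(|\sigma_h||\sigma_v|)$. Hence
\[
\sec_{g_\delta}(\sigma)\geq(1-C\delta^2)|\sigma_h|^2+\kappa_0\delta^{-2}|\sigma_v|^2-C\delta^2|\sigma_m|^2-C\delta|\sigma_h||\sigma_m|-C|\sigma_h||\sigma_v| .
\]
After enlarging $C$, this gives (b).
\end{proof}

\subsection{Proof of Theorem \ref{thmgauge}}
We follow the plan of \cite[Section 3]{GQTT} and \cite{LLY}: a varying connection on a southern cap, and a long thin northern cap. We use a conformal factor in place of their warped fibres, which allows the two caps to be treated without gluing. All constants below can be chosen uniformly in $y\in B$, by compactness, so we suppress $y$ until the last step.

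\subsubsection{The quotient metrics}
Give $G$ its bi-invariant metric of curvature $1$. Let $g$ be an $O(m)$-invariant metric and $\psi$ an $O(m)$-invariant function on $S^m$. Put $\omega=\beta^{-1}d\beta$. For $s\in[0,1]$, consider the metric
\begin{equation}\label{total}
e^{2\delta^2\psi}\Big(g+\delta^2\,\big|u^{-1}du+s\,u^{-1}\omega u\big|^2\Big)\qquad\text{on }S^m\times G\ni(x,u).
\end{equation}
The metric in brackets is a connection metric over $(S^m,g)$, so its fibres are totally geodesic. Since $\beta$ is equivariant, \eqref{total} is invariant under the free action $g_0\cdot(x,u)=(g_0x,g_0u)$ of $G$. We identify the quotient with $S^m\times\{1\}$, and write $\bar g_s$ for the quotient metric. The equivariant map $(x,u)\mapsto(x,\beta(x)u)$ pulls back the metric for $s=0$ to the metric for $s=1$. It induces $f_\beta$ on the quotient. Hence
\begin{equation}\label{pull}
\bar g_1=f_\beta^*\bar g_0 .
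\end{equation}
By O'Neill's formula, $\bar g_s$ has positive curvature if \eqref{total} has positive curvature on the planes orthogonal to the orbits.

\subsubsection{Choice of $g$ and $\psi$}
The metric $g$ will be round on the southern hemisphere. Let $t$ be the distance from the south pole, so that $\omega$ is supported in $\{t<1\}$. Let $C$ be the constant of Lemma \ref{lemthin}(b) for the connection metrics over the round cap $\{t\leq1\}$, and put $a=2C+2$. Let $L\geq1$ be such that $|\xi x|\leq L|\xi||x|$ for $\xi\in\operatorname{Lie}G$ and $x\in\R^m$. Put $\rho=1/(16L^2a)$.

On the northern hemisphere, let $F\in[0,1]$ be the Euclidean distance from the polar axis, and set
\[
g=\frac{dF^2}{1-\kappa(F)}+F^2g_{S^{m-1}} .
\]
Here $\kappa\colon[0,1]\to[0,1]$ is smooth and satisfies
\[
\kappa'>0\text{ on }(0,1],\qquad\kappa(F)=F^2/\rho^2\text{ for }F\leq\rho/2,\qquad\kappa(\rho)\geq1-\rho^2,\qquad\kappa(F)=F^2\text{ near }1 .
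\]
Then $g=dt^2+F(t)^2g_{S^{m-1}}$ is a smooth metric on $S^m$. Its radial and tangential curvatures on the northern hemisphere are $K_{\rm rad}=\kappa'/2F>0$ and $K_{\rm tan}=\kappa/F^2>0$.

Choose $\psi=\psi(t)$ as follows. For $t\leq1$, let $\psi=a\cos t$. Next, $\psi'$ decreases to $-a$ before the equator, and stays equal to $-a$ up to the northern cap $\{F\leq\rho/2\}$. On that cap, whose radius is $\pi\rho/6$, it increases to $0$ with $\psi''\leq4a/\rho$. It vanishes near the north pole. Then everywhere on $S^m$
\begin{equation}\label{balance}
L^2F^2\,(\psi'')_+\leq\tfrac12K_{\rm rad},\qquad 2L^2F\,(\psi'F')_+\leq\tfrac12K_{\rm tan}.
\end{equation}
The first inequality has content only on the northern cap, where $K_{\rm rad}=\rho^{-2}$. The second has content only on the northern hemisphere. There it follows from $4L^2aF^3\sqrt{1-\kappa}\leq\kappa$, which is checked separately on $[0,\rho/2]$, $[\rho/2,\rho]$ and $[\rho,1]$.

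\subsubsection{Positivity over $\{t\leq1\}$}
On this cap, $\Hess\psi\leq-\frac a2g$. On the total space, with the connection metric, the Hessian of $\psi$ agrees with this on horizontal vectors, vanishes on vertical vectors, and has mixed part $O(\delta)$. By Lemma \ref{lemthin}(b), \eqref{traces} and \eqref{conf}, the curvature of \eqref{total} times $e^{2\delta^2\psi}$ is at least
\[
\tfrac12(|\sigma_h|^2+|\sigma_v|^2)+\big(\tfrac a2-C\big)\delta^2|\sigma_m|^2-O(\delta^3)\geq\delta^2-O(\delta^3).
\]
This is positive for small $\delta$.

\subsubsection{Positivity where the connection is trivial}\label{sectriv}
Suppose that $t\geq1$ or $s=0$. Then the metric in brackets in \eqref{total} is a product. A vector orthogonal to the orbits has the form $X+\Lambda X$, where $X$ is tangent to $S^m$ and $\Lambda$ is linear, with $\Lambda\partial_t=0$ and $|\Lambda|\leq LF/\delta$. So for a plane orthogonal to the orbits we have $\sigma_h\neq0$ and
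\[
\sigma_m=X\otimes\Lambda Y-Y\otimes\Lambda X,\qquad|\sigma_m|^2\leq2L^2\delta^{-2}|\sigma_h|^2 .
\]
Split $\sigma_h=\sigma_{\rm rad}+\sigma_{\rm tan}$, where $\sigma_{\rm rad}$ is a multiple of $\partial_t$ and $\sigma_{\rm tan}$ is tangent to the level sets of $t$. The eigenvalues of $\Hess\psi$ are $\psi''$ in the radial direction and $\psi'F'/F$ in the tangential directions. Moreover $\tr_\sigma\Hess\psi$ is the sum of a term $O(|\sigma_h|^2)$ and of $(\Hess\psi\otimes\mathrm{id})(\sigma_m,\sigma_m)$. Hence
\[
\delta^2\tr_\sigma\Hess\psi\leq L^2F^2(\psi'')_+|\sigma_{\rm rad}|^2+2L^2F(\psi'F')_+|\sigma_{\rm tan}|^2+O(\delta^2)|\sigma_h|^2 .
\]
Also $\delta^4|d\psi|^2\leq O(\delta^2)|\sigma_h|^2+O(\delta^4)|\sigma_v|^2$. By \eqref{conf} and \eqref{balance}, the curvature of \eqref{total} times $e^{2\delta^2\psi}$ is at least
\[
\tfrac12K_{\rm rad}|\sigma_{\rm rad}|^2+\tfrac12K_{\rm tan}|\sigma_{\rm tan}|^2-O(\delta^2)|\sigma_h|^2+\big(\delta^{-2}-O(\delta^4)\big)|\sigma_v|^2 .
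\]
This is positive for small $\delta$. The same estimate holds, uniformly, if $\psi$ is multiplied by a number in $[0,1]$. We fix a sufficiently small $\delta$. Then all $\bar g_s$ have positive curvature.

\subsubsection{The homotopy}
There is a path of positively curved metrics from $\bar g_0$ to $g_{S^m}$, in three steps.
\begin{itemize}
\item[(1)] Deform $\psi$ linearly to $0$, as allowed by Section \ref{sectriv}. This ends at a Cheeger deformation of $g$.
\item[(2)] Undo the Cheeger deformation. This preserves positive curvature by O'Neill's formula.
\item[(3)] Deform $\kappa$ linearly to $F^2$.
\end{itemize}
Let $c_y\colon[0,1]\to\{\text{metrics}\}$ be the reverse of this path. It depends only on $G_y$, and it does so smoothly. By \eqref{pull}, we can run through $c_y$, then through the $\bar g_s$, and then backwards through $f_y^*c_y$. After reparametrizing, this is a smooth family of paths from $g_{S^m}$ to $f_y^*g_{S^m}$.

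On a collar of $\partial B$ where $\beta_y\equiv1$, the middle path is constant and the last path retraces the first. There we follow $c_y$ only up to a time which decreases smoothly from $1$ to $0$ as $y$ approaches $\partial B$. This gives the metrics $h_{y,s}$.\qed

\subsection{Proof of Theorem \ref{thmjoin}}
We may assume that $h_{y,s}$ is independent of $s$ near $s=0$ and $s=1$. Together with the round metric, the $h_{y,s}$ then define positively curved metrics on the fibres of $\mathcal E_f$. We may also assume that the centre of $D^{k+1}$ lies outside $B\times[0,1]$. Trivialize $\mathcal E_f$ along the rays from the centre. In the notation of \eqref{clutch}, we obtain a smooth family of positively curved metrics $\hat h_{\theta,s}$ on $S^m$, for $(\theta,s)\in S^k\times[0,1]$, with
\[
\hat h_{\theta,s}=F_\theta^*g_{S^m}\ \text{ near }s=0,\qquad\hat h_{\theta,s}=g_{S^m}\ \text{ near }s=1 .
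\]
We extend it as a constant family for $s\leq0$ and for $s\geq1$.

\subsubsection{A bundle of positively curved discs}
The following is \cite[Lemma 4.1]{GQTT} with parameters. We repeat the short proof.

\begin{lem}\label{lemcone}
If $\eta>0$ is small and $N$ is large, then for all $\theta$ the metric $dr^2+\eta^2r\,\hat h_{\theta,(\log r)/N}$ on $[1,\infty)\times S^m$ has positive curvature, and its slices $\{r\}\times S^m$ have positive definite shape operator.
\end{lem}

\begin{proof}
Put $Q=\hat h^{-1}\partial_s\hat h$. The shape operator is $S=\frac1{2r}(I+Q/N)$. The radial curvature operator is
\[
-\partial_rS-S^2=\frac1{4r^2}\big(I+O(N^{-2})\big).
\]
Let $\kappa_0>0$ be a lower bound for the curvatures of the $\hat h_{\theta,s}$. By the Gauss equation, planes tangent to a slice have curvature at least $\kappa_0/(2\eta^2r)$ once $\eta$ is small. By the Codazzi equation, the components with exactly one radial entry are $O\big(1/(Nr\cdot\eta\sqrt r)\big)$. Every plane has an orthonormal basis $Y$, $a_1\partial_r+a_2X$, with $X,Y$ orthonormal and tangent to a slice. Its curvature is therefore bounded below by a quadratic form in $|a_1|/r$ and $|a_2|/(\eta\sqrt r)$, which is positive definite for large $N$.
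\end{proof}

Let $R=e^N+1$. Choose a smooth function $\phi$ on $[0,R]$ with $\phi''<0$ on $(0,R]$, such that $\phi=\sin r$ near $0$ and $\phi=\eta\sqrt r$ on a neighbourhood of $[1,R]$. Let
\[
\mathcal N=S^k\times D^{m+1}\cup_FS^k\times[1,R]\times S^m\ \xrightarrow{\ \pi\ }\ S^k .
\]
This is a disc bundle with a radial function $r$, and $\Sigma(f)=\mathcal N\cup D^{k+1}\times S^m$, glued by the identity along $r=R$. Give the fibre over $\theta$ the metric
\[
g_\theta=\begin{cases}dr^2+\phi^2g_{S^m}&\text{on }D^{m+1},\\ dr^2+\phi^2\,\hat h_{\theta,(\log r)/N}&\text{on }[1,R]\times S^m .\end{cases}
\]
These metrics are smooth and positively curved. By Lemma \ref{lemcone} and compactness, there is $\mu>0$ such that $\Hess(r^2/2)\geq\mu\,g_\theta$ on every fibre.

\subsubsection{Bending the tube}
Choose a horizontal distribution on $\mathcal N$ which is the product one near $r=R$. Put $g_\delta=\pi^*g_{S^k}+\delta^2g_\theta$. Let $C$ be the constant of Lemma \ref{lemthin}(a), and choose $a\geq2$ with $a\mu\geq C$. Put
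\[
u=-a\delta^2r^2/2 .
\]
In $g_\delta$-orthonormal frames, $|du|=O(\delta)$. The vertical block of $\Hess u$ is $-a$ times the fibrewise Hessian of $r^2/2$, up to an error $O(\delta^2)$. The mixed block is $O(\delta)$, and the horizontal block is $O(\delta^2)$. By \eqref{traces},
\[
-\tr_\sigma\Hess u\geq a\mu\,|\sigma_m|^2-O(\delta).
\]
This cancels the negative term in Lemma \ref{lemthin}(a). So \eqref{conf} gives
\begin{equation}\label{tube}
\sec_{e^{2u}g_\delta}\geq1-O(\delta).
\end{equation}

\subsubsection{Gluing to the join}
Fix $0<c<\phi(R)/(aR)$. Then $c<1$, and $c<\phi'(R)$ because $\phi'(R)=\phi(R)/2R$. Define $\tau_0=O(\delta)$ by
\[
\tan\tau_0=\delta\phi(R)/c .
\]
The part $J_0=\{\tau\geq\tau_0\}$ of $J_c^{k,m}$ is diffeomorphic to $D^{k+1}\times S^m$. On it the metric \eqref{join} is smooth and has $\sec\geq1$.

Multiply the lengths on $(\mathcal N,e^{2u}g_\delta)$ by $e^{-u(R)}\cos\tau_0=1+O(\delta^2)$. Then \eqref{tube} still holds. Near $r=R$ the metric is a doubly warped product. At $r=R$ the radii of $S^k$ and $S^m$ are $\cos\tau_0$ and $c\sin\tau_0$, so the boundary is isometric to $\partial J_0$. The derivatives of the two radii with respect to arc length, in the direction from $\mathcal N$ to $J_0$, are as follows.
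\[
\begin{array}{c|cc}
&\text{radius of }S^k&\text{radius of }S^m\\\hline
\text{in }\mathcal N&-a\delta R&\phi'(R)-O(\delta^2)\\
\text{in }J_0&-\sin\tau_0=-\delta\phi(R)/c+O(\delta^3)&c\cos\tau_0
\end{array}
\]
By the choice of $c$, both derivatives decrease across the seam when $\delta$ is small. So the sum of the two second fundamental forms, for the outward normals, is positive definite.

We now use the following gluing theorem \cite[Theorem A(i)]{RW}, in the form of \cite[Lemma 2.2]{GQTT}. Suppose that two compact manifolds with $\sec>\kappa$ are glued by an isometry of their boundaries, and that the sum of the second fundamental forms is nonnegative. Then the metric can be smoothed in an arbitrarily thin collar so that $\sec>\kappa$. The smoothing is by convolution, so it is arbitrarily $C^0$-small. We obtain smooth metrics on $\Sigma(f)$ with $\sec\geq1-O(\delta)$. After rescaling by a factor $1-O(\delta)$, they have $\sec>1$.

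\subsubsection{Convergence}
It suffices to consider the metrics before smoothing and rescaling. The subset $J_0$ is $O(\delta)$-dense both in $\Sigma(f)$ and in $J^{k,m}_c$. Both spaces have $1$-Lipschitz maps to the unit hemisphere with metric $d\tau^2+\cos^2\tau\,g_{S^k}$, and these maps agree on $J_0$. For the join, forget the factor $S^m$. For $\Sigma(f)$, do the same on $J_0$, and send the fibre of $\mathcal N$ over $\theta$ to $(\tau_0,\theta)$.

Any two points of $\partial J_0$ are joined within $\partial J_0$ by a path whose length exceeds the distance between their images by at most $O(\delta)$. Apply this to the first and last points of a shortest path which lie on $\partial J_0$. We see that the distances induced on $J_0$ by $\Sigma(f)$ and by $J_c^{k,m}$ both agree with its intrinsic distance up to $O(\delta)$. Hence the metrics converge to $J_c^{k,m}$ as $\delta\to0$.\qed

\subsection{Further remarks}

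\begin{rem}
The trivial family is positive, so $S^n$ smooths the same joins as the spheres in Theorems \ref{thmA} and \ref{thmB}. Thus the failure of diffeomorphism stability found in \cite{GQTT} also occurs at limit spaces which contain a unit sphere of arbitrarily large dimension as a join factor.
\end{rem}

\begin{rem}\label{remopen}
Our results leave open whether an exotic $n$-sphere with $n\geq 8$ and $\sec\geq1$ can have $\pack_q>\pi/4$ for $q=n-5$, $n-4$ or $n-3$, and whether an exotic $7$-sphere can do so for $q=3$ or $4$. They also leave open whether $q(n)$ grows linearly along some sequence of dimensions. The number $c$ in our construction is small, so the method gives no exotic sphere with $\sec\geq1$ and radius greater than $\pi/2$.
\end{rem}

\appendix
\section{Data on homotopy groups}\label{app}
We use the following facts.
\begin{itemize}
\item[(1)] Let $p$ be an odd prime, and let $d$ be odd with $0<d<2p(p-1)-2$. The $p$-component of $\pi_{3+d}S^3$ is $\Z/p$ if $d\equiv-1\pmod{2(p-1)}$, and is zero otherwise \cite[Theorem 13.4]{To}.
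\item[(2)] At the prime $3$, we have $\alpha_1\cdot\pi_7^s=0$, and $\pi_{10}^s$ is generated by $\beta_1=\langle\alpha_1,\alpha_1,\alpha_1\rangle$. The class $\alpha_1$ desuspends to $S^3$, and $\beta_1$ desuspends to $S^5$ \cite[Chapter XIII]{To}.
\item[(3)] At the prime $3$, the classes in the third column of Table \ref{table} are nonzero modulo the image of $J$ \cite[Appendix A3]{Ra}.
\end{itemize}

\begin{table}[ht]
\begin{tabular}{ccccc}
\toprule
$n$&$\Sigma^\infty\xi$&class of $\Sigma(f^\alpha)$, up to sign&limit&$q=n-6$\\
\midrule
10&$1$&$\beta_1$&$J_c^{2,7}$&4\\
13&$\alpha_1$&$\alpha_1\beta_1$&$J_c^{5,7}$&7\\
20&$\beta_1$&$\beta_1^2$&$J_c^{12,7}$&14\\
23&$\alpha_1\beta_1$&$\alpha_1\beta_1^2$&$J_c^{15,7}$&17\\
30&$\beta_1^2$&$\beta_1^3$&$J_c^{22,7}$&24\\
40&$\beta_1^3$&$\beta_1^4$&$J_c^{32,7}$&34\\
50&$\beta_1^4$&$\beta_1^5$&$J_c^{42,7}$&44\\
\bottomrule
\end{tabular}
\medskip
\caption{The exotic spheres of Theorem \ref{thmB}}\label{table}
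\end{table}

\end{document}
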